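# 𝒵-stability of simple crossed products by ℤᵏ and of Cuntz–Pimsner algebras of product systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbb Z^k$ act on a separable C\*-algebra of finite nuclear dimension. We prove that the crossed product is $\mathcal Z$-stable whenever it is simple and non-elementary. The same follows for Cuntz–Pimsner algebras of regular product systems over $\mathbb N^k$ with coefficients of finite nuclear dimension. In particular, all simple C\*-algebras of row-finite higher-rank graphs without sources fall under the classification theorem.

## 1. Introduction

Kwaśniewski and Szymański [KS] described the Cuntz–Pimsner algebra $\mathcal O_X$ of a regular product system and gave a criterion for its simplicity. Here *regular* means that the left actions are injective and by compact operators. Once simplicity is known, the main questions are whether $\mathcal O_X$ is either stably finite or purely infinite, and whether it is determined by K-theory and traces. We answer these questions for semigroups with enveloping group $\mathbb Z^k$.

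**Theorem A.** *Let $B$ be a separable C\*-algebra of finite nuclear dimension, with any action of $\mathbb Z^k$. If $B\rtimes\mathbb Z^k$ is simple and non-elementary, then it is $\mathcal Z$-stable.*

Such a crossed product therefore has nuclear dimension at most one [CETWW, CE]. It is stably finite if it has a nonzero densely finite trace, and purely infinite otherwise [Rø].

**Corollary B.** *Let $P$ be a countable semigroup of Ore type with enveloping group $\mathbb Z^k$, for example $\mathbb N^k$. Let $X$ be a regular product system over $P$ with separable fibres, whose coefficient algebra has finite nuclear dimension. If $\mathcal O_X$ is simple and non-elementary, then it is $\mathcal Z$-stable. If the coefficient algebra is of type I, then $\mathcal O_X$ also satisfies the UCT.*

This covers all countable row-finite $k$-graphs without sources, and all regular topological $k$-graphs with finite-dimensional vertex space [KS, §6.4]. Their simple non-elementary C\*-algebras satisfy all hypotheses of the classification theorem. In particular, the unital ones are classified by the Elliott invariant; see [CETWW].

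One ingredient needs no simplicity assumption.

**Theorem C.** *There is a constant $M=M(d,k)$ with the following property. Let $\mathbb Z^k$ act on a separable C\*-algebra $B$ with $\dim_{\rm nuc}B\le d$, and let $a,b\in(B\otimes\mathcal K)_+$. If $n[a]\le n[b]$ in $\mathrm{Cu}(B\rtimes\mathbb Z^k)$ for some $n\geq1$, then $[a]\le M[b]$ there.*

### Previous results

- **Commutative $B$.** Theorem A is due to Toms–Winter, Szabó and Hirshberg–Wu [TW1, Sz, HW]. The last work allows virtually nilpotent groups and non-simple crossed products. Free minimal actions of all amenable groups are treated in [P1].
- **Simple unital $B$.** Results under restrictions on traces include [Wo, GGNV]. The unrestricted case follows from OpenAI's recent equivariant $\mathcal Z$-stability theorem for amenable groups; see [P2], which extends it.
- **General $B$.** Finite nuclear dimension passes to the crossed product when the action has finite Rokhlin dimension [SWZ].
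- **Cuntz–Pimsner algebras.** There are results for single correspondences of finite Rokhlin dimension [BTZ], and for homeomorphisms and partial homeomorphisms twisted by vector bundles [P3].
- **Higher-rank graphs.** The finite/infinite dichotomy follows from [PSS] and the recent comparison theorem for amenable ample groupoids [P4]. Minimal amenable *principal* Cantor groupoids are almost finite or purely infinite [P5]. Groupoids of aperiodic $k$-graphs need not be principal.

The core of $\mathcal O_X$ is usually neither simple nor commutative, and it need not be $\mathcal Z$-stable. Theorem A imposes no condition on the ideals or traces of $B$, and no freeness or Rokhlin condition on the action. To my knowledge it is new even for $k=1$, and even for AF algebras $B$. Corollary B appears to be new even for discrete $k$-graphs.

The dimension hypothesis cannot be dropped [GK]. We do not bound the nuclear dimension of non-simple crossed products.

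### Method

We construct approximately central matrix cones whose defect is a tracially small element of $B$, and then control the defect by Theorem C. This general scheme comes from [HO, Ke, GGNV].

Theorem C is proved in §3 by treating large and bounded ranks separately. Its growth argument is inspired by [DZ]. Sections 4 and 5 establish a form of equivariant property Γ using a martingale. Section 6 constructs matrix cones for one trace at a time, and §7 combines them.

## 2. Conventions and cited results

Let $G=\mathbb Z^k$, with word length $|\cdot|$ and balls $G_t=\{g:|g|\le t\}$. After stabilizing, $B$ is separable and stable, with $\dim_{\rm nuc}B\le d$. Put
$$D=B\rtimes_\alpha G,\qquad \kappa=2(d+1),$$
and let $u_g$ be the canonical unitaries. A superscript $+$ denotes unitization.

Traces are lower semicontinuous and may take the value $\infty$. Our algebras are nuclear, so quasitraces are traces. For $x,y\in\mathrm{Cu}(B)$, write $x\le_{\rm tr}y$ if $d_\sigma(x)\le d_\sigma(y)$ for every trace $\sigma$ on $B$. The classes $x$ and $\alpha_gx$ have the same image in $\mathrm{Cu}(D)$.

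For $\pi\in\widehat B$, put $g\pi=\pi\circ\alpha_{-g}$ and $\mathrm{rk}_\pi a=\operatorname{rank}\pi(a)$. The support projection of $a\geq0$ is $\mathbf 1_a\in B^{**}$.

Finite nuclear dimension has the following consequences in $\mathrm{Cu}(B)$.

**(C)** If $x\le_{\rm tr}y$, then $x\le\kappa y$ [Ro1].

**(R)** If $x'\ll x\le\sum_{i=1}^r y_i$, there are $z_i\le\kappa y_i$ with $x'\ll\sum z_i\le\kappa x$ [TV, Theorem 4.1].

**(D)** If every $\mathrm{rk}_\pi x$ is zero or at least $n$, and $x'\ll x$, there is $w$ with $x'\le nw\le\kappa x$ [RT, Proposition 3.2(ii)].

When $D$ is simple, fix a nonzero positive element $e_0$ of the Pedersen ideal $\mathrm{Ped}(B)$. Let $\mathcal T$ be the compact convex set, possibly empty, of densely finite traces on $D$ with $\tau(e_0)=1$. These traces are faithful and $\alpha$-invariant on $B$. Every finite subset of $\mathrm{Ped}(B)$ lies in a hereditary C\*-subalgebra $B_0\subset\mathrm{Ped}(B)$, and $\mathcal T$ is uniformly bounded on $B_0$. By [Ro2, Proposition 2.2.6], we have:

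**(T)** Let $a,b\in D_+$, $b\ne0$ and $\gamma>0$. Suppose $d_\tau(a)\le\gamma d_\tau(b)$ for all $\tau\in\mathcal T$. For every $\varepsilon>0$ there are $m,n\geq1$ with $n/m\le2\gamma$ and $m[(a-\varepsilon)_+]\le n[b]$.

We use the following criterion of Castillejos, Li and Szabó [CLS, Theorem A and Lemma 2.4]. Here $\|[\varphi,\mathcal F]\|$ is the supremum of $\|[\varphi(z),y]\|$ over contractions $z$ and $y\in\mathcal F$. All order zero maps are completely positive and contractive.

**(Z)** A separable simple nuclear algebra $D\ne\mathbb C$ is $\mathcal Z$-stable if the following holds. For every $n$, finite $\mathcal F\subset D$, $\varepsilon>0$, nonzero $c\in D_+$, and $e$ in a fixed approximate unit, there is an order zero map $\varphi:M_n\to D$ with
$$\|[\varphi,\mathcal F]\|<\varepsilon,\qquad (e(1-\varphi(1))e-\varepsilon)_+\precsim c.$$

We freely use the permanence properties of nuclear dimension [WZ]. Cones over $M_n$ are projective, so order zero maps from $M_n$ lift, and approximately order zero maps are close to order zero maps. Finally, if $a,b\ge0$ and $\|a-b\|<\varepsilon$, then $(a-\varepsilon)_+=c^*bc$ for a contraction $c$.

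## 3. Proof of Theorem C

**Lemma 3.1.** *Let $a,b\in B_+$ satisfy $\|a\|\le1$ and $m[a]\le n[b]$ in $\mathrm{Cu}(D)$. For every $\varepsilon>0$ there are finitely many $x_i\in\overline{bB}u_{g_i}$ with*
$$\sum x_i^*x_i=(a-\varepsilon)_+,\qquad \Big\|\sum x_ix_i^*\Big\|\le n/m.$$

*Proof.* Choose an $n\times m$ matrix $X$ over $\overline{bD}$ with $X^*X=(a-\varepsilon/2)_+\otimes1_m$. Let $x_i$ enumerate the Fourier components of the entries of $m^{-1/2}X$. Applying the conditional expectation onto $B$ gives norm convergent sums
$$\sum x_i^*x_i=(a-\varepsilon/2)_+,\qquad \sum x_ix_i^*\le n/m.$$
Truncate the first sum to within less than $\varepsilon$ of $a$, and multiply each $x_i$ on the right by a suitable common contraction in $B$. ∎

Suppose $n[a_0]\le n[b_0]$ in $\mathrm{Cu}(D)$, with $a_0,b_0\in B_+$. Put $a=(a_0-\varepsilon)_+$ and choose $b\in B_+$ with $[b]=4[b_0]$. Apply Lemma 3.1, with cutoff $1/2$, to a positive contraction in $C^*(a_0)$ that acts as a unit on $a$. After rescaling we obtain
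$$\sum_{i=1}^r x_i^*x_i\ge\mathbf 1_a,\qquad \sum_{i=1}^r x_ix_i^*\le\tfrac12\mathbf 1_b,\qquad x_i\in Bu_{g_i},\quad g_i\in G_R,\tag{3.1}$$
for some $r,R\geq1$.

For finite $S\subset\widehat B$, put $\mathsf a(S)=\sum_{\pi\in S}\mathrm{rk}_\pi a$, and define $\mathsf b(S)$ likewise. Since $\operatorname{Tr}\pi(x_i^*x_i)=\operatorname{Tr}(g_i\pi)(x_ix_i^*)$, we get
$$2\mathsf a(S)\le\mathsf b(G_RS).\tag{3.2}$$

Let $A=\overline{aBa}$. Let $I$ be the intersection of the kernels of the irreducible representations of $A$ of dimension less than $2r$.

### Large ranks

**Lemma 3.2.** *If $a'\in I_+$, then $[a']\le2\kappa^4[b]$ in $\mathrm{Cu}(D)$.*

*Proof.* Put $y_i=x_i^*x_i$ and $Y_i=\sum_{j\ge1}[(y_i-\frac j{2r})_+]\in\mathrm{Cu}(B)$. For every trace $\sigma$ on $B$,
$$2r\,\sigma\big((y_i-\tfrac1{2r})_+\big)\le d_\sigma(Y_i)\le2r\,\sigma(y_i).$$
Also $\sum(y_i-\frac1{2r})_+\ge\sum y_i-\frac12$. Compressing this inequality by an approximate unit of $A$ and using (3.1), we obtain
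$$r[a]\le_{\rm tr}\sum Y_i,\qquad \sum\alpha_{g_i}Y_i\le_{\rm tr}r[b].\tag{3.3}$$

In the hereditary algebra of a representative of $Y_i$, take the ideal annihilated by all irreducible representations of dimension less than $r$. Let $E_i\le Y_i$ be the class of a strictly positive element of this ideal. Then $\mathrm{rk}_\pi E_i$ equals $\mathrm{rk}_\pi Y_i$ if the latter is at least $r$, and is zero otherwise. We claim that
$$r[a']\le_{\rm tr}2\sum E_i.\tag{3.4}$$

First let $\pi$ be irreducible with $\pi(a')\ne0$. Then $\mathrm{rk}_\pi a\ge2r$, so
$$\sum\mathrm{rk}_\pi E_i\ge r\,\mathrm{rk}_\pi a-r^2\ge\tfrac r2\,\mathrm{rk}_\pi a.$$
This proves (3.4) for type I factor traces. It also shows that $a'$ lies in the ideal generated by the $E_i$.

In a type II factor representation, $E_i$ and $Y_i$ have the same support, because no nonzero corner of the factor is generated by a subhomogeneous algebra. So (3.3) gives (3.4) for type II factor traces.

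Finally, a trace that is finite on the right side of (3.4) is densely finite on the ideal generated by the $E_i$. On that ideal it is an integral of factor traces [Di, §8.8]. This proves (3.4).

Now let $x\ll[a']$. By (C), $rx\le2\kappa\sum E_i'$ for some $E_i'\ll E_i$. By (D), choose $w_i$ with $E_i'\le rw_i\le\kappa E_i$. Then
$$x\le_{\rm tr}2\kappa\sum w_i,\qquad \sum\alpha_{g_i}w_i\le_{\rm tr}\kappa[b].$$
Applying (C) to both inequalities gives $x\le2\kappa^4[b]$ in $\mathrm{Cu}(D)$. Take the supremum over $x$. ∎

### Bounded ranks

Put $m=(d+1)(k+1)$ and $\mathcal X=\sum_{g\in G_R}\overline{bB}u_g$. For $y\in\mathcal X^m$, write $|y|^2=\sum_l y_l^*y_l$.

**Lemma 3.3.** *For every positive contraction $f\in A$, there are $y\in\mathcal X^m$ and $a'\in I_+$ such that $|y|^2+a'+1-f$ is invertible in $D^+$.*

*Proof.* Call an ideal $J$ with $I\subset J\subset A$ *good* if the conclusion holds with $J$ in place of $I$. The ideal $A$ is good. If the closed union of a chain is good, then so is one of its members. Suppose that $I$ is not good. By Zorn's lemma there is a maximal ideal $J$ among those that are not good, and $J\neq A$.

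Regard $K=\widehat{A/J}$ as a locally closed subset of $\widehat B$. Its strata
$$K_\ell=\{\pi\in K:\mathrm{rk}_\pi a=\ell\},\qquad 1\le\ell<2r,$$
are locally closed, locally compact and Hausdorff [Di, §3.6].

A compact subset $C$ of $K_\ell$ is closed in $\widehat A$. Indeed, some element of $A$ equals $1$ on $C$ and vanishes on all lower strata. Hence the closure of $C$ stays in the Hausdorff space $K_\ell$.

The support projections of ideals extend to a Boolean homomorphism $E\mapsto z(E)\in Z(B^{**})$, defined on finite unions of locally closed subsets of $\widehat B$. In $D^{**}$ we have $u_gz(E)u_g^*=z(gE)$. For $c\in B$, we have $cz(E)=0$ exactly when $\pi(c)=0$ for all $\pi\in E$.

*Step 1: a constant orbit pattern.* Choose $j$ with $2^j>2r|G_{2jR}|$, and put $\rho=2jR$. The highest nonempty stratum is open in $K$. It contains a nonempty open set $U$ such that, for every $g\in G_{2\rho+4R}$:

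- (a) $gU$ is disjoint from $K$ or lies in a single stratum;
- (b) $g$ fixes $U$ pointwise or $gU\cap U=\emptyset$.

To get (a), shrink finitely many times, using that a dense locally closed set is open. Then (b) follows by further shrinking, since the strata are Hausdorff. Fix $\pi_0\in U$ and put $O_t=G_t\pi_0$.

*Step 2: a finite matching.* Let $S=K\cap O_{\rho+R}$. For $\Sigma\subset S$, put $\mathrm{Nb}(\Sigma)=G_R\Sigma\cap O_\rho$. Choose $\Sigma$ maximizing
$$\mathsf a(\Sigma)-\mathsf b(\mathrm{Nb}(\Sigma)).$$
The maximum is at least zero, so both terms are finite.

Let $t\le\rho-2R$. Removing $\Sigma\cap O_{t+2R}$ from $\Sigma$ removes all of $G_R(\Sigma\cap O_t)$ from $\mathrm{Nb}(\Sigma)$. By (3.2) and maximality,
$$2\mathsf a(\Sigma\cap O_t)\le\mathsf b(G_R(\Sigma\cap O_t))\le\mathsf a(\Sigma\cap O_{t+2R}).$$
If $\pi_0\in\Sigma$, iteration gives $2^j\le2r|G_\rho|$, which is false.

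Put $S_0=S\setminus\Sigma$ and $\Omega=O_\rho\setminus\mathrm{Nb}(\Sigma)$. Then
$$\pi_0\in S_0,\qquad K\cap G_R\Omega\subset S_0.\tag{3.5}$$
Comparing $\Sigma$ with $\Sigma\cup S'$ gives $\mathsf a(S')\le\mathsf b(G_RS'\cap\Omega)$ for every $S'\subset S_0$. Hall's marriage theorem now provides $s_i\in G_{\rho+R}$ and $t_i\in s_i+G_R$, for $1\le i\le n$, such that:

- the list $(s_i\pi_0)$ consists of the points $\pi\in S_0$, each repeated $\mathrm{rk}_\pi a$ times with the same $s_i$;
- the list $(t_i\pi_0)$ lies in $\Omega$ and contains each $\pi$ at most $\mathrm{rk}_\pi b$ times.

*Step 3: local frames.* From now on we shrink $U$ only around $\pi_0$. We may choose a positive contraction $e\in A$ such that $\pi(e)$ is a rank-one projection for every $\pi\in U$.

Suppose $c\in B_+$ and $\mathrm{rk}_{g\pi_0}c\ge q$. After shrinking $U$, there are $v_1,\dots,v_q\in\overline{cBu_ge}$ with
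$$\pi(v_i^*v_j)=\delta_{ij}\pi(e)\qquad(\pi\in U).$$
Indeed, irreducibility gives elements whose Gram matrix is invertible at $\pi_0$. This matrix is continuous on $U$, so we can orthonormalize nearby by functional calculus.

Choose such a frame with $c=a$ at each point of $S_0$, and with $c=b$ at each point of the list $(t_i\pi_0)$. This gives
$$v_i\in\overline{aBu_{s_i}e},\qquad w_i\in\overline{bBu_{t_i}e}.$$
Here one point may be represented by several different $t_i$. By (b), they differ by elements $h$ fixing $U$ pointwise. In that case choose the frame in one degree, and multiply its members on the right by one-element frames in $\overline{eBu_he}$ to obtain the required degrees.

Let $J'\supsetneq J$ be the ideal with $\widehat{A/J'}=K\setminus U$. It is good, so
$$|y|^2+c'+1-f\ \text{ is invertible}\tag{3.6}$$
for some $y\in\mathcal X^m$ and $c'\in J'_+$. Replacing $c'$ by $(c'-\eta)_+$ for small $\eta$, we may assume that $c'$ vanishes on $K\setminus C$ for a nonempty compact set $C\subset U$.

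Put $p=ez(C)$, $V_i=v_iz(C)$ and $W_i=w_iz(C)$. By (a) and (b),
$$V_i^*V_j=W_i^*W_j=\delta_{ij}p,\qquad \sum_jV_jV_j^*=\mathbf 1_a\,z\Big(\bigcup_js_jC\Big).\tag{3.7}$$
The distinct sets $s_iC$ are disjoint and closed in $\widehat A$. Multiply $v_i$ on the left by an element of $A$ that equals $1$ on $s_iC$ and $0$ on the other sets. This leaves $V_i$ unchanged and ensures $v_i^*V_j=\delta_{ij}p$.

*Step 4: general position.* Let $H$ be the pointwise stabilizer of $U$, and put
$$\mathcal P=\overline{\operatorname{span}}\{pBu_hp:h\in H\}.$$
This is a unital C\*-algebra, and its subalgebra $pBp\cong C(C)$ is central. That subalgebra is a corner of a quotient of $A$, so $\dim C\le d$. In each fibre $\mathcal P_\pi$, the image of $pBu_hp$ is at most one-dimensional, because $x^*x'$ and $xx^*$ are scalars for all its elements $x,x'$.

By (b), the matrices $T_l=(W_i^*y_lV_j)_{ij}$ have entries in the algebraic span of the spaces $pBu_hp$, $h\in H$. We claim there are arbitrarily small $\lambda_l\in C(C)$ such that
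$$\sum_{l=1}^m(T_l-\lambda_l)^*(T_l-\lambda_l)\ \text{ is invertible in }M_n(\mathcal P).\tag{3.8}$$

Divide the indices into $d+1$ blocks of size $k+1$. Consider one block, say $T_1,\dots,T_{k+1}$, in one fibre. There are $N^{k+1}$ ordered monomials $T_1^{n_1}\cdots T_{k+1}^{n_{k+1}}$ with $0\le n_i<N$. They lie in a space of dimension $O(N^k)$. Hence some nonzero polynomial $Q$, written in this order, satisfies $Q(T)=0$.

If $\sum_{l\le k+1}(T_l-\mu_l)^*(T_l-\mu_l)$ is not invertible for scalars $\mu_l$, then in some representation the $T_l$ have a common eigenvector with eigenvalues $\mu_l$. Thus $Q(\mu)=0$. So arbitrarily small scalars make this sum invertible in the given fibre, and hence in nearby fibres.

We therefore have an open cover of $C$ such that, on each member, every block has suitable small scalars. Refine it to a finite closed cover made of $d+1$ families of pairwise disjoint sets. Assign one block to each family. On the sets of that family, define the functions $\lambda_l$ of that block to be the chosen scalars, and extend them by Tietze's theorem. The sum in (3.8) is then invertible in every fibre, which proves the claim.

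Lift $\lambda_l$ to a small $\tilde\lambda_l\in\overline{eBe}$, and replace $y_l$ by
$$y_l-\sum_iw_i\tilde\lambda_lv_i^*\in\mathcal X.$$
This replaces $T_l$ by $T_l-\lambda_l$ and preserves (3.6). We may thus assume that $\sum T_l^*T_l$ is invertible.

*Step 5: the contradiction.* Let $c$ be strictly positive in $J$. Since $J$ is not good, $|y|^2+c+1-f$ is not invertible. The universal representation of $D$ therefore contains a unit vector $\xi$ with
$$y_l\xi=0\ \text{ for all }l,\qquad J\xi=0,\qquad f\xi=\xi.$$
In particular, $\xi=\mathbf 1_az(K)\xi$.

The operator $W_i^*y_l$ has right support under $z(\bigcup_{g\in G_R}(t_i-g)C)$. By (a), (b) and (3.5), each set $(t_i-g)C$ either misses $K$ or equals some $s_jC$. So (3.7) gives
$$0=W_i^*y_l\xi=\sum_j(T_l)_{ij}V_j^*\xi\qquad\text{for all }i,l.$$
Hence every $V_j^*\xi$ is zero. Since $\pi_0\in S_0$, the set $C$ is one of the $s_jC$, and so $z(C)\xi=0$. It follows that $c'\xi=0$, contradicting (3.6). ∎

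*Proof of Theorem C.* In Lemma 3.3, take $f$ acting as a unit on $(a-\eta)_+$. Compress the resulting invertible element by $(a-\eta)_+^{1/2}$. This gives $(a-\eta)_+\precsim|y|^2+a'$. By Lemma 3.2,
$$[(a-\eta)_+]\le(m+2\kappa^4)[b].$$
Let $\eta,\varepsilon\to0$. The theorem holds with $M=4(d+1)(k+1)+8\kappa^4$. ∎

## 4. Central elements of mean zero

In §§4–6 we assume that **$D$ is simple and $B$ has no nonzero finite-dimensional hereditary subalgebra**. Simplicity implies that $B$ has no nontrivial invariant ideal.

**Lemma 4.1.** *For nonzero $b\in B_+$ and $n\ge1$, there is a nonzero positive $s\in\overline{bBb}$ with $n[s]\le[b]$ in $\mathrm{Cu}(D)$.*

*Proof.* Choose orthogonal nonzero positive elements $b_1,\dots,b_n\in\overline{bBb}$, and put $s_1=b_1$. By simplicity, there is inductively some $y_i\in\bigcup_gBu_g$ such that $s_i=|b_iy_is_{i-1}|^2\ne0$. Then $s_i\in\overline{bBb}$, and $s_n\precsim b_i$ in $D$ for all $i$. Take $s=s_n$. ∎

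For the rest of this section and in §5, assume $\mathcal T\ne\emptyset$. Put $\theta=1/(4d+4)$.

**Lemma 4.2.** *There is $L=L(d)$ with the following property. For every positive contraction $c\in\mathrm{Ped}(B)$ and every $n\geq1$, there are $q,q'\in B$ such that, for all $\tau\in\mathcal T$,*
$$0\le q\le c,\qquad 0\le q'\le\tfrac Lnc,\qquad \tau(q)=\tau(q'),\qquad \tau(q^2)\ge\frac{\tau(c^2)-2\theta\tau(c)}{Ln}.$$

*Proof.* Put $b=(c-\theta)_+$, $x=[b]$ and $x'=[(c-2\theta)_+]\ll x$. Then $d_\tau(x')\ge\tau(c^2)-2\theta\tau(c)$. If $x'=0$, take $q=q'=0$.

Otherwise put $C_0=2\kappa^4$. We first find $v'\ll v$ in $\mathrm{Cu}(B)$ with
$$v\le C_0x,\qquad d_\tau(x')\le n\,d_\tau(v'),\qquad n\,d_\tau(v)\le C_0d_\tau(x)\qquad(\tau\in\mathcal T).\tag{4.1}$$

By Lemma 4.1, choose a nonzero class $s\le x$ with $nd_\tau(s)\le d_\tau(x)$ for all $\tau$. Choose $x'\ll x''\ll x$. The translates of $s$ generate $B$ as an ideal, so $x''\le\sum_{i=1}^r\alpha_{-g_i}s$ for suitable $g_i$. By (R), there are $z_i'\ll z_i\le\kappa\alpha_{-g_i}s$ with
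$$x'\le\sum z_i',\qquad \sum z_i\le\kappa x.$$

Every rank of $Z=ns+\sum\alpha_{g_i}z_i$ is zero or at least $n$. By (D), there are $w'\ll w$ with
$$\sum\alpha_{g_i}z_i'\le nw',\qquad nw\le\kappa Z.$$
Put $z_0=s$ and $g_0=0$. By (C), $w\le\kappa^2\sum_{i\ge0}\alpha_{g_i}z_i$. By (R), there are $v_i'\ll v_i\le\kappa^3\alpha_{g_i}z_i$ with $w'\le\sum v_i'$ and $\sum v_i\le\kappa w$. Since $\tau$ is invariant, the classes $v=\sum\alpha_{-g_i}v_i$ and $v'=\sum\alpha_{-g_i}v_i'$ satisfy (4.1).

Functional calculus on a representative of $v$ gives a positive contraction $f$ with $[f]\le v$, with $\tau(f^2)\ge d_\tau(v')$, and with
$$f=\sum_{j=1}^{C_0}y_j^*y_j,\qquad y_j\in\overline{bB}.$$
The positive contraction $q_0=C_0^{-1}\sum y_jy_j^*$ lies in $\overline{bBb}$. It satisfies
$$\tau(q_0^2)\ge C_0^{-2}\sum_j\tau((y_j^*y_j)^2)\ge C_0^{-3}\tau(f^2)\ge\frac{d_\tau(x')}{C_0^3n},\qquad d_\tau(q_0)\le\frac{C_0^2}nd_\tau(b).$$

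By compactness of $\mathcal T$, choose $\varepsilon>0$ with $\tau((q_0-\varepsilon)_+^2)\ge\frac12\tau(q_0^2)$ for all $\tau$. By (T) and Lemma 3.1,
$$(q_0-\varepsilon)_+=\sum x_i^*x_i,\qquad \sum x_ix_i^*\le\frac{2C_0^2}n\mathbf 1_b,$$
where both sums lie in $B$. Put $q=\theta\sum x_i^*x_i$ and $q'=\theta\sum x_ix_i^*$. Since $\theta\mathbf 1_b\le c$, the lemma holds with $L=2C_0^3/\theta^2$. ∎

**Proposition 4.3.** *There are $\gamma>0$ and a net of self-adjoint contractions $\Delta_\lambda\in B$ such that, for every $x\in\mathrm{Ped}(B)_+$ and uniformly in $\tau\in\mathcal T$,*
$$\|[\Delta_\lambda,x]\|\to0,\qquad \tau(\Delta_\lambda x)\to0,\qquad \tau(\Delta_\lambda^2x)\ge\gamma\tau(x)-o(1).$$

*Proof.* It suffices to do this in each hereditary C\*-subalgebra $B_0\subset\mathrm{Ped}(B)$, with $\gamma$ depending only on $d$.

Take nuclear dimension approximations of $B_0$, and precompose them with $x\mapsto e^{1/2}xe^{1/2}$, where $e$ runs through an approximate unit. Suppressing the sequence index, we get
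$$B_0^+\xrightarrow{\ \psi=(\psi_j)\ }\bigoplus_jM_{r_j}\xrightarrow{\ \varphi\ }B_0.$$
Here $\psi$ is completely positive and contractive, and $\Phi=\varphi\psi$ satisfies $\|\Phi(x)-ex\|\to0$ for $x\in B_0^+$. The summands split into families $J_0,\dots,J_d$, on each of which $\varphi$ has order zero.

If $\Theta$ and $\Phi-\Theta$ are completely positive, Stinespring's theorem gives, for $x\in B_0$,
$$\|\Theta(x)-\Theta(1)x\|^2\le\|\Phi(1)\|\,\|\Phi(x^*x)-\Phi(x^*)x-x^*\Phi(x)+x^*\Phi(1)x\|\to0.\tag{4.2}$$
Taking adjoints shows that $\Theta(1)$ is asymptotically central.

Let $c_j$ be the image under $\varphi$ of a minimal projection of $M_{r_j}$. Identify the hereditary algebra generated by $\varphi(M_{r_j})$ with $M_{r_j}\otimes\overline{c_jBc_j}$, so that $\varphi(y)=y\otimes c_j$. Fix $n\ge L$, and apply Lemma 4.2 to $c_j$ to get $q_j,q_j'$. Define
$$\Phi_l=\sum_{j\in J_l}\psi_j(\cdot)\otimes c_j,\qquad \Theta_l=\sum_{j\in J_l}\psi_j(\cdot)\otimes q_j,\qquad \Theta_l'=\sum_{j\in J_l}\psi_j(\cdot)\otimes q_j'.$$
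Estimate (4.2) applies to all these maps. Let $E_l,P_l,P_l'$ be their values at $1$, and put $P=\sum P_l$ and $P'=\sum P_l'$. For $x\in(B_0)_+$,
$$\tau((P-P')x)=o(1),\qquad \|P\|\le1+o(1),\qquad \|P'\|\le L/n+o(1).$$

Since $0\le\operatorname{Tr}(\psi_j(1)\psi_j(x))\le\operatorname{Tr}\psi_j(x)$, we have
$$\begin{aligned}\tau(P_l^2x)&=\sum_{j\in J_l}\operatorname{Tr}(\psi_j(1)\psi_j(x))\,\tau(q_j^2)+o(1)\\&\ge\frac{\tau(E_l^2x)-2\theta\tau(E_lx)}{Ln}-o(1).\end{aligned}$$
The cross terms $\tau(P_lP_{l'}x)=\tau(P_l\Theta_{l'}(x))+o(1)$ are asymptotically nonnegative. Moreover, $\sum E_l^2\ge4\theta(\sum E_l)^2$. Therefore
$$\tau(P^2x)\ge\frac{2\theta}{Ln}\tau(x)-o(1).$$
Using $(P-P')^2\ge\frac12P^2-P'^2$, we conclude that
$$\tau((P-P')^2x)\ge\Big(\frac\theta{Ln}-\frac{L^2}{n^2}\Big)\tau(x)-o(1).$$
Choose $n$ so that the bracket is positive, and put $\Delta=(P-P')/2$. ∎

## 5. Almost invariant halving

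**Proposition 5.1.** *Let $\mathcal F\subset D$ and $\mathcal G\subset\mathrm{Ped}(B)$ be finite, and let $\varepsilon>0$. There are orthogonal positive contractions $p_1,p_2\in B^+$ with*
$$\|[p_i,y]\|<\varepsilon,\qquad |\tau(p_ix)-\tfrac12\tau(x)|<\varepsilon\qquad(y\in\mathcal F,\ x\in\mathcal G,\ \tau\in\mathcal T).$$

*Proof.* Fix a finite set $F\subset G$ and $0<\delta<1/2$. For small $\eta>0$, the probability weight $\xi(g)$ proportional to $e^{-\eta|g|}$ satisfies
$$|\xi(g-s)-\xi(g)|\le\delta\xi(g)\qquad(g\in G,\ s\in F).$$
Choose $r$ with $\xi(0)^2(1+\gamma)^r\ge2$. Put $\beta=\delta2^{-r}$ and choose $N\ge1/(\beta^2\delta)$.

*Step 1: commuting copies.* Take $rN$ copies of the index set of Proposition 4.3, each with a cofinal ultrafilter. Form the ultrapower of $B^+$ for the iterated limit $\lim_{\lambda_1}\cdots\lim_{\lambda_{rN}}$. Let $\Delta^{(i)}$ be represented by $(\Delta_{\lambda_i})$, and put
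$$\mathcal A_i=C^*(1,\alpha_g(\Delta^{(i)}):g\in G).$$
These algebras commute with each other and with $B$. Let $\mathcal A$ be the C\*-algebra they generate.

Consider all functionals on $\mathcal A$ of the form
$$\rho(z)=\lim_\lambda\frac{\tau_\lambda(z_\lambda x)}{\tau_\lambda(x)},\qquad 0\ne x\in\mathrm{Ped}(B)_+,\quad \tau_\lambda\in\mathcal T.$$
They are tracial states. Indeed, $x^{1/2}\in\mathrm{Ped}(B)$, so the Leibniz rule shows that $[z_\lambda,x]\to0$ in trace norm, uniformly on $\mathcal T$.

Let $z\ge0$ belong to the algebra generated by $\mathcal A_1,\dots,\mathcal A_{i-1}$. It has a positive representative depending only on the first $i-1$ indices. Applying Proposition 4.3 to $\alpha_{-g}(x^{1/2}z_\lambda x^{1/2})$ gives
$$\rho(z\alpha_g(\Delta^{(i)}))=0,\qquad \rho(z\alpha_g(\Delta^{(i)})^2)\ge\gamma\rho(z).\tag{5.1}$$

Split the indices into $N$ consecutive blocks of length $r$. Let $Q_j$ be the product of the elements $1+\Delta^{(i)}$ in block $j$, and put
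$$y_j=\sum_g\xi(g)\alpha_g(Q_j).$$
The $y_j$ commute, and $0\le y_j\le2^r$. Fix $s\in F$ and write $y_j'=\alpha_s(y_j)$. Then $-\delta y_j\le y_j-y_j'\le\delta y_j$.

If $z\ge0$ lies in the algebra of the earlier blocks, then $\rho(z\,\cdot)$ is a positive trace on the algebra of block $j$. Using (5.1) and $y_j\geq\xi(0)Q_j$, we get
$$\begin{gathered}\rho(zy_j)=\rho(zy_j')=\rho(z),\qquad \rho(zy_j^2)\ge2\rho(z),\\ \rho(z(y_j-y_j')^2)\le\delta^2\rho(zy_j^2).\end{gathered}\tag{5.2}$$

*Step 2: a classical martingale.* We use Connes' joint distribution trick [Co]. Left multiplication by the $y_j$ and right multiplication by the $y_j'$ are commuting operators on $L^2(\rho)$. Their joint spectral measure makes them classical random variables with
$$\mathbb E[f(y)f'(y')]=\rho(f(y)f'(y')).$$

Let $\mathbb E_{j-1}$ denote conditioning on all variables of index less than $j$. In (5.2), take $z=f(y)^{1/2}f'(y')f(y)^{1/2}$, where $f,f'\ge0$ depend only on those indices. This yields
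$$\begin{gathered}\mathbb E_{j-1}y_j=\mathbb E_{j-1}y_j'=1,\qquad \mathbb E_{j-1}(y_j-1)^2\ge1,\\ \mathbb E_{j-1}(y_j-y_j')^2\le2\delta^2\,\mathbb E_{j-1}(y_j-1)^2.\end{gathered}$$

Put $\sigma(t)=\min(1,t/\delta,(1-t)/\delta)$ on $[0,1]$, and define
$$S_0=\tfrac12,\qquad S_j=S_{j-1}+\beta\sigma(S_{j-1})(y_j-1).$$
Define $S_j'$ in the same way from the $y_j'$. Both are $[0,1]$-valued martingales.

Let $\nu$ be the first time either leaves $[\delta,1-\delta]$, with $\nu=N$ if this does not happen earlier. Up to time $\nu$, their increments are $\beta(y_j-1)$ and $\beta(y_j'-1)$. Orthogonality of increments gives
$$\beta^2\mathbb E\nu\le\mathbb E(S_\nu-\tfrac12)^2\le\tfrac14,\qquad \mathbb E(S_\nu-S_\nu')^2\le2\delta^2\,\mathbb E(S_\nu-\tfrac12)^2\le\delta^2.$$
In particular, $\mathbb P(\nu=N)\le\delta$.

Let $\zeta\in\{0,1\}$ be an endpoint nearest to $S_\nu$. When $\nu<N$, we have $|S_\nu-\zeta|\le\delta+|S_\nu-S_\nu'|$. Hence
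$$\mathbb E|S_\nu-\zeta|\le3\delta,\qquad \mathbb E|S_\nu'-\zeta|\le4\delta.$$
The variable $\zeta$ is known at time $\nu$, and $t\mapsto|t-\zeta|$ is affine on $[0,1]$. By optional sampling, the same bounds hold for $S_N$ and $S_N'$.

Now $S_N$ is a continuous function of $y_1,\dots,y_N$, independent of $\rho$ and $s$. It defines a positive contraction $p\in\mathcal A$. For all the states $\rho$ and all $s\in F$,
$$\rho(p)=\tfrac12,\qquad \rho(p-p^2)\le3\delta,\qquad \rho((p-\alpha_s(p))^2)\le7\delta.$$

*Step 3: invariance in norm.* Put $\bar p=|F|^{-1}\sum_{s\in F}\alpha_s(p)$, and set
$$p_1=(2\bar p-1)_+,\qquad p_2=(1-2\bar p)_+.$$
We have $\|\bar p-p\|_{2,\rho}\le\sqrt{7\delta}$ and $0\le t-(2t-1)_+\le2t(1-t)$. Thus $\rho(p_i)=\frac12+O(\sqrt\delta)$, with an absolute constant.

If $F$ is a sufficiently invariant Følner set, the $p_i$ are almost fixed in norm by the generators of $G$. They commute with $B$, so they almost commute with $\mathcal F$. Take $\delta$ small, lift $\bar p$ to positive contractions, and choose a suitable coordinate. The trace estimates are uniform because the families $(\tau_\lambda)$ were arbitrary. ∎

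## 6. Matrix cones in a single representation

Let $\mathcal H(n,\mathcal F,\varepsilon)$ be the set of positive contractions $h\in B$ for which there is an order zero map $\varphi:M_n\to D$ with
$$\|\varphi(1)-h\|<\varepsilon,\qquad \|[\varphi,\mathcal F]\|<\varepsilon.$$

**Proposition 6.1.** *Let $N$ be a von Neumann algebra with separable predual and a $G$-action. Let $\pi:B\to N$ be an equivariant homomorphism with weakly dense range. Suppose that $N$ is of type II, or that $\pi$ is the GNS representation of $\tau|_B$ for some $\tau\in\mathcal T$. Then $1$ lies in the strong closure of $\pi(\mathcal H(n,\mathcal F,\varepsilon))$.*

*Proof. Reduction.* Let $N^\omega$ be the Ocneanu ultrapower. All crossed products below are C\*-crossed products. It suffices to find an order zero map
$$\varphi_0:M_n\to N^\omega\rtimes G$$
that commutes with the image of $\mathcal F$ to within less than $\varepsilon$, and such that $\varphi_0(1)$ belongs to $N$ and is strongly close to $1$.

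Indeed, Kaplansky's density theorem gives $N^\omega=\mathcal E/\mathcal I$. Here $\mathcal E\subset\ell^\infty(B)$ is an invariant C\*-algebra containing the constants, and $\mathcal I$ consists of the sequences whose images tend to zero strongly\* along $\omega$.

Lift $\varphi_0$ to an order zero map $\varphi_1$ into $\mathcal E\rtimes G$. Lift $\varphi_0(1)$ to a positive contraction $h_1\in\mathcal E$. Choose an approximate unit $(f)$ of $\mathcal I$ that is quasicentral in $\mathcal E\rtimes G$.

The maps $(1-f)\varphi_1(\cdot)(1-f)$ are asymptotically of order zero. Their commutators with $\mathcal F$ have limiting norm less than $\varepsilon$. Their values at $1$ are asymptotic to $(1-f)h_1(1-f)$, which still lifts $\varphi_0(1)$. Perturb to an order zero map and evaluate at a suitable coordinate. This proves the reduction.

The type I and type II summands of $N$ are invariant, so we treat them separately.

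*Type II.* Since $B$ is nuclear, $N$ is injective. Thus $N\cong N\bar\otimes\mathcal R$, where $\mathcal R$ is the hyperfinite II$_1$ factor [Co]. Szabó and Wouters [SW] proved that every action of a countable amenable group on a semifinite McDuff algebra with separable predual is cocycle conjugate to its tensor product with $\mathrm{id}_{\mathcal R}$. Central sequences of matrix units in $\mathcal R$ therefore give a unital embedding $\varphi_0:M_n\to(N^\omega\cap N')^G$.

*Type I.* Since $B$ is stable, we may write $N=L^\infty(Z,\mu)\bar\otimes\mathcal B(\ell^2)$, with trace $\mu\otimes\operatorname{Tr}$ and $\mu$ invariant. Almost every fibre representation $\pi_\zeta$ is irreducible and takes values in the compact operators.

No set $E$ of positive measure meets each orbit at most once. Otherwise
$$\int_E\sum_{\zeta'\in G\zeta}\operatorname{Tr}\pi_{\zeta'}(e_0)\,d\mu(\zeta)\le1.$$
For almost every $\zeta\in E$, the representation $\bigoplus_{\zeta'\in G\zeta}\pi_{\zeta'}$ would then send $e_0$ to a compact operator. Its kernel is invariant, so it is faithful. This contradicts our assumption on hereditary subalgebras.

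Finite Borel equivalence relations have Borel transversals. It follows that, for every measurable $E$, almost every point of $E$ has infinitely many points of its orbit in $E$.

**Claim.** Let $E$ have constant stabilizer $H$. Let $\mathcal Y$ be a finite subset of $\bigcup_{h\in H}\pi(B)u_h$, and let $\delta>0$. Up to a null set, $E$ is a countable disjoint union of sets $E_0$ that admit $n\times n$ matrix units $v_{ij}\in N\rtimes G$ with
$$\sum_iv_{ii}=1_{E_0},\qquad \|[v_{ij},y]\|<\delta\quad(y\in\mathcal Y).$$

By exhaustion, it suffices to find one such $E_0$ of positive measure. Automorphisms of $N$ that fix the centre are inner. So there are unitaries $w_g\in Nu_g$ implementing the action on $L^\infty(Z)$ tensored with the identity. The elements $w_g^*w_hw_gw_h^*$ lie in $N$ and commute with $N$. Hence
$$w_g^*w_hw_g=\chi_{g,h}w_h,\qquad \chi_{g,h}\in L^\infty(Z,\mathbb T).$$

Write each $y\in\mathcal Y$ as $c_yw_h$, where $c_y$ is compact-operator-valued. Shrink $E$ so that all the $c_y$ are nearly constant in norm on $E$. For any $q$, there are $g_1,\dots,g_q$ and a set $E'$ of positive measure such that the $g_iE'$ are disjoint subsets of $E$. With $v_i=w_{g_i}1_{E'}$,
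$$v_i^*yv_i=1_{E'}\,c_y(g_i\,\cdot)\,\chi_{g_i,h}\,w_h.$$

Shrink $E'$ so that the finitely many functions $\chi_{g_i,h}$ are nearly constant on it. If $q$ is large, the pigeonhole principle in $\mathbb T^{\mathcal Y}$ gives $n$ indices for which the elements $v_i^*yv_i$ are within $\delta$ of each other, for every $y$. For these indices put $v_{ij}=v_iv_j^*$. Then
$$[v_{ij},y]=v_i(v_j^*yv_j-v_i^*yv_i)v_j^*,$$
which proves the claim.

To construct $\varphi_0$, we may assume that $\mathcal F$ consists of generators $y=xu_s$ with $\|x\|\le1$ and $|s|\le1$. We identify them with their images in $N\rtimes G$.

The orbit relation on $Z$ is hyperfinite [CFW]. Fix $R\geq1$. For a finite Borel subrelation, with classes $[\zeta]$, put
$$\vartheta(\zeta)=\tfrac1R\max\{t\in\{0,\dots,R\}:G_t\zeta\subset[\zeta]\}.$$
Then $\|[\vartheta,y]\|\le1/R$ for $y\in\mathcal F$. By choosing the subrelation large, we make $\vartheta$ strongly close to $1$.

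Partition a transversal into countably many sets $E$ on which the stabilizer $H$ is constant and $[\zeta]=F_E\zeta$. Here $F_E\subset G$ is finite, and its elements are distinct modulo $H$. The function $\vartheta$ is constant on each $tE$, $t\in F_E$. Refine the partition using the claim, with
$$\mathcal Y=\{u_{t'}^*xu_su_t:xu_s\in\mathcal F,\ t,t'\in F_E,\ s+t-t'\in H\}.$$
Keep finitely many of the resulting pieces, and put
$$f_{ij}=\sum_E\sum_{t\in F_E}u_tv_{ij}^Eu_t^*,\qquad \varphi_0(e_{ij})=\vartheta f_{ij}.$$
The $f_{ij}$ are matrix units commuting with $\vartheta$, so $\varphi_0$ has order zero. If enough pieces are kept, $\varphi_0(1)\in N$ is strongly close to $1$.

Let $y=xu_s\in\mathcal F$. If $\vartheta>0$ on $t'E$, there is a unique $t\in F_E$ with $s+t-t'\in H$. For a retained piece,
$$1_{t'E}[f_{ij},y]=u_{t'}[v_{ij}^E,u_{t'}^*yu_t]u_t^*.$$
For a discarded piece, the left side is zero. These operators have mutually orthogonal left supports and mutually orthogonal right supports. Hence
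$$\|[\varphi_0(e_{ij}),y]\|\le\delta+1/R,$$
which can be made arbitrarily small. ∎

## 7. Proof of Theorem A

First suppose that $B$ has a nonzero finite-dimensional hereditary subalgebra. Choose a nonzero projection $p$ with $pBp=\mathbb Cp$. Each space $pBu_gp$ is zero or is spanned by a unitary of $pDp$. The degrees of the nonzero spaces form a subgroup of $\mathbb Z^k$. Thus $pDp$ is $\mathbb C$ or a simple noncommutative torus.

In the first case $D$ is elementary. In the second, $pDp$ is approximately divisible [BKR], hence $\mathcal Z$-stable [TW2], and so is $D$.

From now on, the standing assumption of §§4–6 holds.

**Lemma 7.1.** *For every nonzero $c\in D_+$, there is a nonzero $b\in B_+$ with $b\precsim c$.*

*Proof.* We first show that Proposition 6.1 applies to some faithful $\pi$. This is clear if $\mathcal T\ne\emptyset$. If $B$ is not of type I, Glimm's theorem [Gl] gives a type II factor representation $\pi_0$ on a separable Hilbert space, and we take $\pi=\bigoplus_g\pi_0\circ\alpha_g$.

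The remaining case, $B$ of type I and $\mathcal T=\emptyset$, cannot occur. Indeed, $B$ would contain a positive norm-one element $a_0$ with all ranks at most one. Put $a=(a_0-1/2)_+$. The hypothesis of (T) is vacuous, so (T) and Lemma 3.1 give (3.1), and hence (3.2), with $b=a$. If $\pi_0(a)\ne0$, iteration gives
$$2^j\le\mathsf a(G_{jR}\pi_0)\le|G_{jR}|\qquad\text{for all }j,$$
which is impossible.

By simplicity, $[e_0]\le n[c]$ for some $n$. Lemma 4.1 gives a norm-one $s\in B_+$ with $n[s]\le n[c]$. Put $s_0=(s-1/2)_+$, and choose $X\in M_n(D)$ with $X^*(c\otimes1_n)X=s_0\otimes1_n$.

Let $\mathcal F$ contain $c$, $s_0$, and the entries of $X$ and $X^*$. For $h\in\mathcal H(n,\mathcal F,\varepsilon)$ with associated map $\varphi$, put $Y=\sum\varphi(e_{ij})X_{ij}$. Up to errors that tend to zero with $\varepsilon$,
$$Y^*cY\approx\varphi(1)^2s_0\approx hs_0h.$$
Fix $\varepsilon$ so that the total error is less than $1/8$. By Proposition 6.1, we can choose $h$ with $\|hs_0h\|>1/4$. Take $b=(hs_0h-1/8)_+$. ∎

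**Lemma 7.2.** *If $\mathcal T\ne\emptyset$ and $e\in\mathrm{Ped}(B)_+$, then*
$$\inf_{h\in\mathcal H(n,\mathcal F,\varepsilon)}\ \sup_{\tau\in\mathcal T}\tau(e(1-h)e)=0.$$

*Proof.* Write $\mathcal H=\mathcal H(n,\mathcal F,\varepsilon)$. Let $\mathcal C\subset C(\mathcal T,\mathbb R)$ be the closure of the set of nonnegative affine functions $\tau\mapsto\tau(e(1-h)e)$, $h\in\mathcal H$.

We show that $\mathcal C$ is convex. Let $h_1,h_2\in\mathcal H$ have associated maps $\varphi_1,\varphi_2$. Take $p_1,p_2$ from Proposition 5.1, with errors tending to zero. The maps $\sum_ip_i^{1/2}\varphi_i(\cdot)p_i^{1/2}$ are asymptotically of order zero.

Since $p_1\perp p_2$, each of the two errors in the definition of $\mathcal H$ is asymptotically at most the larger of the corresponding errors for $\varphi_1$ and $\varphi_2$. After a small perturbation of the map, we find that
$$h=\sum_ip_i^{1/2}h_ip_i^{1/2}$$
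eventually lies in $\mathcal H$. Moreover, uniformly on $\mathcal T$,
$$\tau(ehe)=\sum_i\tau(p_ih_ie^2)+o(1)=\tfrac12\sum_i\tau(eh_ie)+o(1).$$
So the closed set $\mathcal C$ contains midpoints and is convex.

If the lemma failed, Hahn–Banach separation would give a probability measure on $\mathcal T$ whose integrals over $\mathcal C$ have a positive lower bound. Its barycentre $\tau$ would satisfy $\inf_{h\in\mathcal H}\tau(e(1-h)e)>0$. This contradicts Proposition 6.1. ∎

We now verify (Z). Fix $n,\mathcal F,\varepsilon,c$ and a positive contraction $e\in\mathrm{Ped}(B)$. Such elements $e$ contain an approximate unit for $D$. By Lemmas 7.1 and 4.1, there is a nonzero $b\in B_+$ with $M[b]\le[c]$, where $M$ is the constant of Theorem C.

If $\mathcal T\ne\emptyset$, then $\inf_\tau d_\tau(b)>0$. By Lemma 7.2, choose $h\in\mathcal H(n,\mathcal F,\varepsilon)$, with associated map $\varphi$, so that $a=(e(1-h)e-\varepsilon)_+\in B$ satisfies
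$$d_\tau(a)\le\varepsilon^{-1}\tau(e(1-h)e)\le\tfrac12d_\tau(b)\qquad(\tau\in\mathcal T).$$
If $\mathcal T=\emptyset$, take $h=0$ and $\varphi=0$; this condition is then vacuous.

By (T) and Theorem C, $[(a-\eta)_+]\le M[b]$ for every $\eta>0$. Thus $a\precsim c$, and
$$(e(1-\varphi(1))e-2\varepsilon)_+\precsim a\precsim c.$$
Since $\varepsilon$ was arbitrary, (Z) shows that $D$ is $\mathcal Z$-stable. ∎

## 8. Proof of Corollary B

Let $A$ be the coefficient algebra, with $\dim_{\rm nuc}A\le d$, and let $\iota:P\to\mathbb Z^k$ be the canonical map. By [KS, Theorem 3.8], $\mathcal O_X$ is the C\*-algebra of a Fell bundle with fibres
$$\mathcal O_{\iota(p)-\iota(q)}=\varinjlim_r\mathcal K(X_{qr},X_{pr}).$$
Each $\mathcal K(X_r)$ is Morita equivalent to an ideal of $A$. Hence the unit fibre $\mathcal O_0$ has nuclear dimension at most $d$.

Since $X_{pr}=\overline{X_{pr}\langle X_r,X_r\rangle}$ and $pP$ is cofinal in $P$, we have
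$$\overline{\operatorname{span}}\,\mathcal O_{\iota(p)}\mathcal O_{\iota(p)}^*=\mathcal O_0.\tag{8.1}$$

The crossed product of $\mathcal O_X$ by the gauge action is
$$B=\mathcal O_X\rtimes\mathbb T^k\cong\overline{\operatorname{span}}\{\mathcal O_{g-h}\otimes e_{gh}:g,h\in\mathbb Z^k\}.$$
Let $I_g$ be the ideal generated by the corner $\mathcal O_0\otimes e_{gg}$. It is Morita equivalent to $\mathcal O_0$, and (8.1) gives $I_{g+\iota(p)}\subset I_g$. Since $\mathbb Z^k=\iota(P)-\iota(P)$, these ideals form a directed family with dense union. Therefore $\dim_{\rm nuc}B\le d$.

By Takai duality, $B\rtimes\mathbb Z^k\cong\mathcal O_X\otimes\mathcal K$, so Theorem A applies.

If $A$ is of type I, then $\mathcal O_0$, the $I_g$, $B$ and $B\rtimes\mathbb Z^k$ lie successively in the bootstrap class. Thus $\mathcal O_X$ satisfies the UCT. ∎

## References

- [BKR] B. Blackadar, A. Kumjian, M. Rørdam, *Approximately central matrix units and the structure of noncommutative tori*, K-Theory 6 (1992).
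- [BTZ] N. Brown, A. Tikuisis, A. Zelenberg, *Rokhlin dimension for C\*-correspondences*, arXiv:1608.03214.
- [CE] J. Castillejos, S. Evington, *Nuclear dimension of simple stably projectionless C\*-algebras*, Anal. PDE 13 (2020).
- [CETWW] J. Castillejos, S. Evington, A. Tikuisis, S. White, W. Winter, *Nuclear dimension of simple C\*-algebras*, Invent. Math. 224 (2021).
- [CFW] A. Connes, J. Feldman, B. Weiss, *An amenable equivalence relation is generated by a single transformation*, Ergodic Theory Dynam. Systems 1 (1981).
- [CLS] J. Castillejos, K. Li, G. Szabó, *On tracial 𝒵-stability of simple non-unital C\*-algebras*, arXiv:2108.08742.
- [Co] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).
- [Di] J. Dixmier, *C\*-algebras*, North-Holland, 1977.
- [DZ] T. Downarowicz, G. Zhang, *Symbolic extensions of amenable group actions and the comparison property*, Mem. Amer. Math. Soc. 281 (2023).
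- [GGNV] E. Gardella, S. Geffen, P. Naryshkin, A. Vaccaro, *Dynamical comparison and 𝒵-stability for crossed products of simple C\*-algebras*, Adv. Math. 438 (2024).
- [GK] J. Giol, D. Kerr, *Subshifts and perforation*, J. Reine Angew. Math. 639 (2010).
- [Gl] J. Glimm, *Type I C\*-algebras*, Ann. of Math. 73 (1961).
- [HO] I. Hirshberg, J. Orovitz, *Tracially 𝒵-absorbing C\*-algebras*, J. Funct. Anal. 265 (2013).
- [HW] I. Hirshberg, J. Wu, *Long thin covers and nuclear dimension*, arXiv:2308.12982.
- [Ke] D. Kerr, *Dimension, comparison, and almost finiteness*, J. Eur. Math. Soc. 22 (2020).
- [KS] B. K. Kwaśniewski, W. Szymański, *Topological aperiodicity for product systems over semigroups of Ore type*, arXiv:1312.7472.
- [PSS] D. Pask, A. Sierakowski, A. Sims, *Unbounded quasitraces, stable finiteness and pure infiniteness*, Houston J. Math. 45 (2019).
- [Ro1] L. Robert, *Nuclear dimension and n-comparison*, Münster J. Math. 4 (2011).
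- [Ro2] L. Robert, *The cone of functionals on the Cuntz semigroup*, Math. Scand. 113 (2013).
- [RT] L. Robert, A. Tikuisis, *Nuclear dimension and 𝒵-stability of non-simple C\*-algebras*, Trans. Amer. Math. Soc. 369 (2017).
- [Rø] M. Rørdam, *The stable and the real rank of 𝒵-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).
- [SW] G. Szabó, L. Wouters, *Dynamical McDuff-type properties for group actions on von Neumann algebras*, J. Inst. Math. Jussieu 23 (2024).
- [SWZ] G. Szabó, J. Wu, J. Zacharias, *Rokhlin dimension for actions of residually finite groups*, Ergodic Theory Dynam. Systems 39 (2019).
- [Sz] G. Szabó, *The Rokhlin dimension of topological ℤᵐ-actions*, Proc. Lond. Math. Soc. 110 (2015).
- [TV] H. Thiel, E. Vilalta, *Covering dimension of Cuntz semigroups*, Adv. Math. 394 (2022).
- [TW1] A. Toms, W. Winter, *Minimal dynamics and K-theoretic rigidity: Elliott's conjecture*, Geom. Funct. Anal. 23 (2013).
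- [TW2] A. Toms, W. Winter, *𝒵-stable ASH algebras*, Canad. J. Math. 60 (2008).
- [Wo] L. Wouters, *Equivariant 𝒵-stability for single automorphisms on simple C\*-algebras with tractable trace simplices*, arXiv:2105.04469.
- [WZ] W. Winter, J. Zacharias, *The nuclear dimension of C\*-algebras*, Adv. Math. 224 (2010).

The following papers are cited only for comparison and are not used in the proofs.

- [P1] *Comparison and almost finiteness for actions of amenable groups*, arXiv:2609.23702.
- [P2] *Equivariant 𝒵-stability for amenable actions*, arXiv:2611.00995.
- [P3] *C\*-algebras associated to homeomorphisms twisted by vector bundles over finite dimensional spaces*, arXiv:2202.10311; *Cuntz–Pimsner algebras of partial automorphisms twisted by vector bundles II*, arXiv:2506.16630.
- [P4] *Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability*, arXiv:2610.08511.
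- [P5] *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.
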